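# Longest cycle transversals: half the clique number suffices in chordal graphs, and no constant suffices in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every 2-connected chordal graph with clique number ω, some ⌊ω/2⌋ vertices meet all longest cycles. This improves the bound ω−3 of Gutiérrez and the bound 2⌈ω/3⌉ of Harvey and Payne. We also construct, for every t, a 2-connected graph in which any t vertices are missed by a longest cycle, and a connected graph with the same property for longest paths. This answers a question of Walther and Zamfirescu, and shows that any bound for partial k-trees must grow with k.

## 1. Introduction

Let lct(G) be the minimum size of a vertex set meeting every longest cycle of G. Define lpt(G) in the same way for longest paths. Let ω be the clique number of G. The length |P| of a path or cycle P is its number of edges.

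### Previous results

Gutiérrez [6] proved two bounds for 2-connected graphs: lct(G) ≤ k−1 for partial k-trees, and lct(G) ≤ max{1, ω−3} for chordal graphs.

*Chordal graphs.* Harvey and Payne [8] proved lct(G) ≤ 2⌈ω/3⌉ in the 2-connected case. For connected chordal graphs they proved lpt(G) ≤ 4⌈ω/5⌉, and Cerioli et al. [3] proved lpt(G) ≤ max{1, ω−2}. To my knowledge, these and the bound of [6] are the best known bounds in terms of ω. In terms of the order n, Long, Milans and Wigal [9] proved the incomparable bounds lct(G) = O(log n) and lpt(G) = O(log² n).

*Partial k-trees and general graphs.* Let f(k) be the maximum of lct(G) over all 2-connected partial k-trees. Then f(k) ≤ k−1 [6] and f(3) = 1 [7]. For general graphs, Norin, Steiner, Thomassé and Wollan [13] proved the bound √(8n), for lct in the 2-connected case and for lpt in the connected case.

The largest previously known value of either parameter in these classes is, to my knowledge, 3 (see [5, 16, 9]). Walther and Zamfirescu asked whether the two parameters are bounded by an absolute constant. In [2] this question is described as having been open for fifty years.

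### New results

**Theorem 1.** Let G be a chordal graph with clique number ω.

- (a) If G is 2-connected, then lct(G) ≤ ⌊ω/2⌋.
- (b) If G is connected, then lpt(G) ≤ ⌊ω/2⌋ + 2.

Part (a) is strictly better than both earlier bounds in terms of ω for every ω ≥ 7. The same holds for part (b) when ω ≥ 9. For k-trees, part (a) replaces the bound k−2 of [6] by ⌈k/2⌉.

**Theorem 2.** For every t ≥ 1 there are a 2-connected graph G with lct(G) > t and a connected graph G′ with lpt(G′) > t. Both have at most exp(O(t⁸)) vertices.

A graph on at most k vertices is a partial k-tree. So Theorem 2 gives the first unbounded lower bound on f:

$$f(k)=\Omega\big((\log k)^{1/8}\big).$$

I do not lower the upper bound k−1 for arbitrary partial k-trees. The conjecture of [6] that lct(G) = 1 for 2-connected chordal graphs also remains open.

### Sources of the ideas

In Section 2, the orientation of a clique tree follows [6, 8], and Lemma 5 is due to Harvey and Payne [8]. Replacing a segment by a longest ear is an idea used in [9]. The new point is that a longest cycle avoiding the ear's component must contain *both* ends of the ear. This lets us split a single separator into two halves.

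In Section 3, we use expanders to force copies of a variable to agree, as Papadimitriou and Yannakakis did [14]. The ring gadget resembles the Noon–Bean reduction [12], and the switching argument is in the style of Sauer and Spencer [15].

## 2. Chordal graphs

Theorem 1 is trivial for complete graphs, so assume that G is connected, chordal and not complete. Let K be a maximal clique. Then |K| ≥ 2 and K ≠ V(G).

A *K-ear* is a path of length at least 2 with both ends in K and no interior vertex in K. Its interior lies in one component of G−K. For such a component H, let N(H) ⊆ K be its set of neighbours.

**Lemma 3.** Let Q be a longest K-ear, with ends u, v and interior in the component H. Let C be a longest cycle or a longest path of G that avoids H and has at least two vertices in K. Then C contains both u and v.

*Proof.* Call a subpath of C between consecutive vertices of K a *segment*. A segment is an edge or a K-ear, so its length is at most |Q|.

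Suppose that u ∉ C. If v ∈ C, choose a segment with ends v and w, and replace it by Q followed by the edge uw. If v ∉ C, choose any segment, with ends x and y, and replace it by xu, Q, vy. In both cases C becomes longer, a contradiction. The argument for v is symmetric. ∎

**Lemma 4.**

- (a) If G is 2-connected, there are a component H of G−K and distinct u, v ∈ N(H) such that every longest cycle avoiding H contains both u and v.
- (b) There are a component H of G−K and a vertex u ∈ N(H) such that every longest path avoiding H contains u.

We call these vertices the *anchors* of H.

*Proof.* (a) By 2-connectivity a K-ear exists. Take Q, u, v, H as in Lemma 3. Let C be a longest cycle avoiding H, and let L = |C|. By Lemma 3, it suffices to show that C has at least two vertices in K.

If C misses K, take two disjoint paths from K to C, each meeting K and C only at its ends. Add the longer arc of C between them. If C meets K only in a vertex z, take a shortest path in G−z from K−z to C−z. Add the longer arc of C from its end to z.

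In either case we obtain a K-ear Q′ that avoids H and has length greater than L/2. Then also |Q| > L/2. The ears Q and Q′ have disjoint interiors, so together with at most two edges of K they form a cycle. This cycle is longer than L, a contradiction.

(b) Let L be the length of a longest path. Suppose first that every longest path has at least two vertices in K. If a K-ear exists, apply Lemma 3. Otherwise every longest path uses an edge of K. It then contains all of K, since a missing vertex could be inserted into that edge. So any H and u will do.

Now suppose that some longest path has at most one vertex in K. Join it to K by a shortest, possibly trivial, path and keep its longer half. This gives a path Q of length at least L/2 that starts at some u ∈ K and otherwise lies in a component H of G−K.

Suppose a longest path P avoids H ∪ {u}. Since G−H is connected, we can extend Q from u along a shortest path to P in G−H, and then along the longer half of P. The result has length at least L+1, a contradiction. ∎

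### Choosing a separator

By Gavril's theorem [4], G has a tree decomposition whose bags are its maximal cliques. Apply Lemma 4 at every bag K, using part (a) for cycles and part (b) for paths. The resulting component lies in one branch of the tree at K. Let K select the tree edge leading to that branch.

A tree has fewer edges than nodes, so some edge KK′ is selected by both of its ends. Put S = K ∩ K′. Then S is a clique and |S| ≤ ω−1.

The two sides of this tree edge partition V(G)∖S into sets A and B, with no edges between them. The components chosen at K′ and at K lie in A and in B, respectively. Their anchors lie in S. Therefore:

**(C)** In the cycle case, there are two pairs of vertices in S such that a longest cycle missing a vertex of each pair meets both A and B.

**(P)** In the path case, there is a set U ⊆ S with 1 ≤ |U| ≤ 2 such that every longest path avoiding U meets both A and B.

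**Lemma 5** ([8]). Let C₁ and C₂ each meet both A and B. Suppose that either

- both are longest cycles, or
- both are longest paths with no end in S, and they have the same number of ends in A.

Then C₁ and C₂ have a common vertex in S.

*Proof.* Suppose not. Let Aᵢ be the subgraph formed by the edges of Cᵢ with an end in A, and let Bᵢ be formed by its other edges. Each is a nonempty disjoint union of nontrivial paths. Every end of these paths lies in S or is an end of Cᵢ, and each path has at least one end in S. Moreover, A₁ and B₂ are vertex-disjoint.

In the cycle case, all ends of the components of A₁ ∪ B₂ lie in S. So edges of the clique S join these components into one cycle. In the path case, exactly two ends lie outside S, and they belong to different components. So edges of S join the components into one path. In both cases at least one edge is added.

Do the same with A₂ ∪ B₁. The two resulting cycles or paths have total length greater than |C₁| + |C₂|, a contradiction. ∎

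### Proof of Theorem 1(a)

The two pairs in (C) are equal, disjoint, or share one vertex. So we can order S in such a way that each pair is consecutive. Assign the vertices alternately to S₁ and S₂. Each Sᵢ contains a vertex of each pair, and

$$|S_i|\le\lceil(\omega-1)/2\rceil=\lfloor\omega/2\rfloor .$$

Suppose that for i = 1, 2 some longest cycle Cᵢ avoids Sᵢ. By (C), both cycles meet A and B. They have no common vertex in S = S₁ ∪ S₂, contrary to Lemma 5. Hence S₁ or S₂ meets every longest cycle. ∎

### Proof of Theorem 1(b)

We use Lovász's theorem [10]: if a ≥ 2r ≥ 2 and the r-subsets of an a-set are coloured with fewer than a−2r+2 colours, then two disjoint subsets have the same colour.

Put t = ⌊ω/2⌋+2 and suppose that lpt(G) > t. By (P), the set S meets every longest path, so r := |S|−t ≥ 1.

For each r-subset T of S∖U, choose a longest path avoiding the t-set S∖T. This path meets A and B by (P). It has no end in S, since otherwise it could be extended by a vertex of U. Colour T by the number of ends of this path in A.

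This uses at most three colours, whereas

$$|S\setminus U|-2r+2\ \ge\ 2t-|S|\ \ge\ 4 .$$

So two disjoint sets have the same colour, and their paths contradict Lemma 5. ∎

## 3. Proof of Theorem 2

We first build a graph Γ of large girth, with a list of admissible edge sets at each vertex. Any even subgraph that is admissible at almost all vertices will miss at least h vertices. On the other hand, there will be admissible subgraphs that miss exactly h vertices, including any t prescribed ones. We then replace the vertices of Γ by gadgets in which an inadmissible edge set costs length.

### 3.1 Two auxiliary lemmas

Given a set Y of edges of a graph, call a vertex *mixed* if it is incident both with an edge in Y and with an edge outside Y.

**Lemma 6.** There is an absolute integer κ ≥ 2 with the following property. For all g ≥ 1 and D ≥ κ^g, there is a connected graph X such that:

1. X has exactly D vertices, all of degree 2 or 6, and has girth greater than g.
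2. If Y ⊆ E(X) has μ mixed vertices, then min{|Y|, |E(X)∖Y|} ≤ κμ.

*Proof.* For every large prime q ≡ 1 (mod 4), Lubotzky, Phillips and Sarnak [11] construct a connected 6-regular graph on q(q²−1) or q(q²−1)/2 vertices. Its girth is at least 2 log₅ q, and its second largest eigenvalue is at most 2√5.

Take κ ≥ 624 sufficiently large. By the prime number theorem for arithmetic progressions, there is such a prime with D^{1/3}/2 ≤ q ≤ D^{1/3}. The corresponding graph X₀ has between D/20 and D vertices, and girth greater than g. By the standard eigenvalue bound [1], at least (6−2√5)|U|/2 ≥ |U|/2 edges leave any set U containing at most half of its vertices.

Replace the edges of X₀ by paths of length at most 8, called *threads*, to obtain a graph X with exactly D vertices. This is possible because 22|V(X₀)| ≥ D. Property 1 holds.

Given Y, colour a vertex of X₀ red if all its edges in X belong to Y, and blue otherwise. At most 6μ threads contain a mixed vertex, counting their ends. Every thread with differently coloured ends contains one. Hence the smaller colour class U has at most 12μ vertices.

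Consider the threads with no mixed vertex and no end in U. If their ends are red, they all lie in Y. If their ends are blue, they all avoid Y. The remaining threads have at most 8(6μ+72μ) = 624μ edges in total. This proves property 2. ∎

**Lemma 7.** Let (Vₐ) be a finite family of D-subsets of a set V, with each element in at most r members. Let X be a graph on D vertices with maximum degree at most 6 and girth greater than g ≥ 2. If D ≥ (6r)^{g+1}, then there are edge-disjoint copies Xₐ of X, with V(Xₐ) = Vₐ, whose union has girth greater than g.

*Proof.* Place the copies arbitrarily. Regard their union Γ as a loopless multigraph, in which two parallel edges form a cycle of length 2. Suppose that a shortest cycle Z has length ℓ ≤ g.

The cycle Z is not contained in one copy. So at some vertex u it uses one edge of a copy Xₐ and one edge of another copy. Fewer than (6r)^{g+1} vertices are within distance g of u. Choose u′ ∈ Vₐ at distance greater than g from u. Interchange u and u′ in the copy Xₐ only, and call the new union Γ′. The edges of Z form a path in Γ′.

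Let Z′ be a cycle of Γ′ of length at most ℓ. We claim that its edges also form a cycle in Γ. This is clear if Z′ avoids u and u′.

Otherwise, cut Z′ at its vertices in {u, u′} into one or two pieces. In Γ, each piece is a trail with the same interior vertices and with ends in {u, u′}. Its ends coincide, because u and u′ are at distance greater than g. So each piece is a cycle of Γ, and has length at least ℓ. There is therefore only one piece, which proves the claim.

Thus Γ′ has no cycle shorter than ℓ, and has fewer cycles of length ℓ than Γ. Repeating the operation removes all cycles of length at most g. ∎

### 3.2 The base graph

Fix t ≥ 1 and define the following parameters, in this order:

$$m=3t,\qquad h=\binom m3,\qquad r=3(m+1),\qquad s=17!!\,(m+2)^3,$$

$$R=\lfloor162\ln(9s)\rfloor+1,\qquad W=R(7s-1),\qquad b=hW+4,\qquad g=\kappa rb,$$

$$n=(6\kappa r)^{g+1},\qquad D=\binom{n-1}2,\qquad N=\binom n3 .$$

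Here 17!! = 17·15⋯1 is the number of pairings of an 18-set. We have D ≥ n > max{b+2, m+3, 3h}, and therefore N = nD/3 > h(6r)^{g+1}.

A *labelling* is a map λ from a subset of [n] = {1,…,n} to {0,…,m}. With the conventions λ(0) = 0 and λ(n+1) = m, call λ *valid* if

$$\lambda(q)-\lambda(p)\le q-p-1\quad\text{for all }p<q\text{ in }\operatorname{dom}\lambda\cup\{0,n+1\}.$$

We need three facts.

- **(L1)** A valid labelling leaves at least m points unlabelled. To see this, sum the inequalities over consecutive elements of dom λ ∪ {0, n+1}.
- **(L2)** For every m-set Z ⊆ [n], the labelling λ_Z(p) = |Z ∩ [p]| of [n]∖Z is valid.
- **(L3)** Restrictions of valid labellings are valid. Every invalid labelling has an invalid restriction to one or two points.

Let I be the set of pairs (p, j) for which the one-point labelling p ↦ j is valid. By (L2), every p ∈ [n] occurs in such a pair.

The vertices of Γ are the N three-element subsets of [n]. For each (p, j) ∈ I, place a copy X_{p,j} of the graph from Lemma 6 on the D triples containing p. Each triple lies in at most r copies. By Lemma 7, we may choose the copies to be edge-disjoint and their union Γ to have girth greater than g.

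Any two copies share a vertex, so Γ is connected. All its degrees are even, so it has no bridge.

Let v be a triple, and let λ be a valid labelling with ∅ ≠ dom λ ⊆ v. The set of edges at v that belong to the copies X_{p,λ(p)}, for p ∈ dom λ, is called *admissible at v*. There are at most (m+2)³ admissible sets at v. Each has positive even size at most 18. Every edge at v belongs to at least one of them.

For Y ⊆ E(Γ), let Y(v) be the set of edges of Y at v. Call v *good* if Y(v) is admissible, and *empty* if Y(v) = ∅.

**Lemma 8.** Let Y ⊆ E(Γ), and suppose that at most b vertices are not good.

- (a) If all degrees in Y are even, then at least h vertices are empty.
- (b) If exactly two vertices have odd degree in Y, then their distance in Γ is at most g.

*Proof.* For a ∈ I, let μₐ be the number of mixed vertices of Xₐ with respect to Y ∩ E(Xₐ). A vertex that is mixed in some copy is not good, so Σμₐ ≤ rb. By Lemma 6, there is a set J ⊆ I such that

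$$F=Y\,\triangle\,\bigcup_{a\in J}E(X_a)$$

has at most κrb = g edges. All degrees in each Xₐ are even, so F and Y have the same vertices of odd degree. In case (b), F therefore contains a path between the two odd vertices, as required.

In case (a), all degrees in F are even. Also F contains no cycle, because Γ has girth greater than g. Thus F = ∅, and Y is the union of the copies indexed by J. Note that Y(v) determines which pairs (p, j) with p ∈ v belong to J.

If J contained two pairs with the same first coordinate p, then none of the D > b triples containing p would be good. Hence J is the graph of a labelling λ.

If λ were invalid, (L3) would give one or two points such that no triple containing them is good. There are at least n−2 > b such triples. So λ is valid.

By (L1), at least m points are unlabelled. Every triple of unlabelled points is empty, which gives at least h empty vertices. ∎

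### 3.3 The graph G

A *pattern* at v is a partition of an admissible set at v into pairs. There are at most s patterns at v, and each has at most nine pairs. List them as π₁,…,π_s, with repetitions if necessary.

Choose maps φᵢ : [R] → πᵢ with the following property:

**(∗)** Whenever i ≠ j, α ∈ πᵢ and β ∈ πⱼ, some ρ ∈ [R] has φᵢ(ρ) = α and φⱼ(ρ) = β.

Such maps exist, since independent uniformly random choices fail with probability at most (9s)²e^{−R/81} < 1. In particular, each φᵢ is onto.

We now define a graph G° with edge lengths.

**Ports.** For each edge e of Γ there is one vertex, called the *port* e.

**Rings.** For each vertex v of Γ there are R disjoint cycles, called *rings*. Ring ρ is

$$x_1^\rho\,y_1^\rho\,x_2^\rho\,y_2^\rho\cdots x_s^\rho\,y_s^\rho\,x_1^\rho .$$

The edges $x_i^\rho y_i^\rho$ have length 3, and the other ring edges have length 4. So each ring has length 7s.

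**Links.** For each v, each index i and each pair {e, f} ∈ πᵢ, let ρ₁,…,ρ_ℓ be the rings that φᵢ maps to {e, f}. Add the edges

$$e\,x_i^{\rho_1},\quad y_i^{\rho_1}x_i^{\rho_2},\quad\dots,\quad y_i^{\rho_{\ell-1}}x_i^{\rho_\ell},\quad y_i^{\rho_\ell}f .$$

These edges are called *links*. Together with the rings ρ₁,…,ρ_ℓ they form an *i-chain*. A link at a port has length 1, and a link between two rings has length 2.

The rings and links made for v form the *gadget of v*. Every ring vertex is incident with exactly one link. For each i, every ring lies on exactly one i-chain. By (∗), two chains of the same gadget with different indices share a ring.

Let G be obtained from G° by replacing each edge by a path of the corresponding length. The cycles of G correspond to those of G°, with the same lengths. Assign each vertex of G to a triple as follows. Ring vertices and subdivision vertices in the gadget of v are assigned to v. A port e is assigned to either end of e.

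**Lemma 9.** G is 2-connected.

*Proof.* It suffices to show that G°−w is connected for every vertex w of G°.

Every ring remains connected after w is deleted, and at most one link between two rings is lost. In each gadget, choose indices i ≠ j whose links between rings all survive. This is possible since s ≥ 3. Every ring lies on an i-chain, and every i-chain shares a ring with every j-chain. So the remaining ring vertices of each gadget lie in one component.

Every port has links into both of its gadgets, and deleting w affects at most one port. Since Γ is connected and has no bridge, the rings of all gadgets lie in one component. Every remaining port still has a link to that component. ∎

### 3.4 Longest cycles

Let C be either a cycle of G° that is not a ring, or a path of G° whose two ends are ring vertices.

The *score* of a ring is the total length of its edges in C, plus the number of links of C incident with it. The score of a gadget is the sum of the scores of its rings. By the choice of link lengths, the length of C is the sum of the scores of all gadgets.

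Let Y_C be the set of edges e = uv of Γ such that, at the port e, C uses one link into the gadget of u and one into the gadget of v.

Every port has degree 0 or 2 in C. Counting the edges of C that leave the ring vertices of a gadget therefore gives

$$|Y_C(v)|\equiv\text{the number of ends of }C\text{ in the gadget of }v \pmod 2. \tag{1}$$

**Lemma 10.** Every gadget has score at most W. If the gadget of v has score W, then v is good for Y_C.

*Proof.* Consider a ring, and suppose that C omits j of its edges. Then j ≥ 1. If C uses the link at a ring vertex, it omits a ring edge at that vertex. So C uses at most 2j links at this ring, and the ring's score is at most

$$7s-3j+2j\le 7s-1 .$$

The score is 7s−1 only if C omits exactly one edge, of the form $x_i^\rho y_i^\rho$, and uses exactly the two links at its ends. In that case we say that the ring *selects* i.

It follows that a gadget has score at most R(7s−1) = W, with equality only if each of its rings selects an index.

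Suppose that equality holds at v. If a ring selects i, its neighbouring rings on the i-chain are incident with used links of index i, so they also select i. Hence all rings on that chain select i. Chains with different indices share a ring, so all rings of the gadget select the same index i.

Thus C uses exactly the links of the i-chains in this gadget. Each port occurring in πᵢ has exactly one used link into the gadget, and every other port has none. So Y_C(v) is the admissible set partitioned by πᵢ. ∎

Put L = (N−h)W.

**Lemma 11.** For every m-set Z ⊆ [n], G has a cycle C_Z of length L that avoids all vertices assigned to triples contained in Z. It traverses every ring edge of length 4 in every other gadget.

*Proof.* Let Y be the union of the copies X_{p,λ_Z(p)} over all p ∉ Z. Its vertices are exactly the N−h triples not contained in Z. They are all good, by (L2) and (L3). The graph Y is connected and has even degrees, so it has an Euler tour.

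At each vertex v of Y, the tour pairs up the edges of Y(v). This pairing is a pattern πᵢ at v, and we fix one such index i for v. Replace each passage e, v, f of the tour by the i-chain between the ports e and f. Traverse each ring ρ on that chain using all its edges except $x_i^\rho y_i^\rho$.

Each port of Y is visited once, and so is each ring in these N−h gadgets. No other port or ring is visited. The result is a cycle in which each of these gadgets has score W. ∎

**Lemma 12.** The longest cycles of G have length L.

*Proof.* Let C be a longest cycle, viewed in G°. By Lemma 11 its length is at least L > W ≥ 7s. So C is not a ring, and by Lemma 10 it meets the rings of at least two gadgets.

The N gadget scores are integers, each at most W, and their sum is at least NW−hW. Hence at most hW ≤ b of them are less than W. By Lemma 10, at most b vertices are not good for Y_C. By (1), all degrees in Y_C are even. Lemma 8(a) now gives at least h empty vertices.

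The cycle can pass from one gadget to another only through a port in Y_C. Since it meets at least two gadgets, it does not meet the rings of any empty vertex. Those gadgets have score 0, so the length of C is at most (N−h)W = L. ∎

Now take any t vertices of G. Their assigned triples contain at most 3t = m points in total, so they are all contained in some m-set Z. By Lemmas 11 and 12, C_Z is a longest cycle avoiding these t vertices. Hence **lct(G) > t**.

### 3.5 Longest paths

Every ball of radius g in Γ has fewer than (6r)^{g+1} vertices, and N > h(6r)^{g+1}. So we can greedily choose h+1 *special* vertices of Γ at pairwise distance greater than g.

In the gadget of each special vertex, mark one ring edge of length 4 and call its two ends *roots*. Obtain G′ from G by attaching a pendant path of length Λ = |E(G)|+1 at every root. Assign the new vertices to the corresponding special triple.

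A path of G′ that has edges in at most one pendant path is shorter than 2Λ. So every longest path of G′ consists of two whole pendant paths and a path Q of G between two distinct roots.

We claim that |Q| ≤ L−4.

- Suppose the two roots lie in the same gadget. Then Q either is the subdivided marked edge, or forms a cycle together with it. The claim follows from L ≥ 8 and Lemma 12.
- Suppose the roots lie in the gadgets of distinct special vertices u and v, and that |Q| ≥ L−4. By Lemma 10, at most hW+4 = b vertices are not good for Y_Q. By (1), exactly u and v have odd degree in Y_Q. By Lemma 8(b), their distance in Γ is at most g, a contradiction.

So every path of G′ has length at most 2Λ+L−4.

Given t vertices of G′, choose an m-set Z containing their assigned triples. Only h triples are contained in Z, so some special triple is not. Delete its subdivided marked edge from C_Z, keeping the two roots, and add the two pendant paths at those roots. This gives a path of length 2Λ+L−4 that avoids the t given vertices. Hence **lpt(G′) > t**.

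### 3.6 Size

As t grows, s and h are O(t³), and R = O(log t). Thus W = O(t³ log t), g = O(t⁷ log t), and log n = O(t⁷ log² t).

The graph G has 9sRN edges, and G′ has at most (2h+3)(9sRN+1) vertices. So both graphs have at most exp(O(t⁸)) vertices. This completes the proof of Theorem 2. ∎
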